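\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\begin{center}
{\Large\bf Blow-up of the velocity and the tension\\[.5ex] of an inextensible closed string}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that a smooth inextensible closed string in $\mathbb{R}^3$, moving without external forces, can reach infinite velocity and infinite tension in finite time.
The velocity blows up in $L^p$ for every $p>2$, although its $L^2$ norm is conserved, and the string forms no kink.
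Smooth initial data with this behavior are dense in $H^m\times H^{m-1}$ for every $m<2$.
We determine the blow-up rates. They show that the blow-up criterion of Iguchi and Takayama is sharp and that a criterion of Beale--Kato--Majda type is false.
The singularity is produced by a cascade of helical wave packets, which behave like elastic impacts in a chain of rigid rods.
\end{abstract}

\section{Introduction}
This paper deals with singularities in the free motion of an inextensible closed string.
Its position $\bm{x}(s,t)\in\mathbb{R}^3$ and its tension $\tau(s,t)$, where $s\in\mathbb{T}=\mathbb{R}/2\pi\mathbb{Z}$ is the arc length, obey
\begin{equation}\label{Eq}
\ddot{\bm{x}}=(\tau\bm{x}')',\qquad |\bm{x}'|=1 \quad\mbox{in}\quad\mathbb{T}\times(0,T).
\end{equation}
A dot stands for $\partial_t$ and a prime for $\partial_s$.
We call initial data $(\bm{x}_0,\bm{x}_1)$ admissible if $|\bm{x}_0'|=1$ and $\bm{x}_0'\cdot\bm{x}_1'=0$.

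Iguchi and Takayama \cite{IT} proved that \eqref{Eq} is locally well-posed in $H^m\times H^{m-1}$ for integers $m\geq3$, and that a finite maximal time $T$ forces
\begin{equation}\label{Crit}
\int_0^T\|\bm{x}''(t)\|_{H^1}^2\dd t=\infty.
\end{equation}
They expect singularities to occur and ask of what kinds they can be.
The most drastic possibility is that the velocity itself becomes infinite, as in an idealized crack of a whip.
Our main result says that this happens, even though the string is uniform and has no free end, and that it happens near every smooth state.

\begin{theorem}\label{Th}
Let $(\bm{x}_0,\bm{x}_1)\in C^\infty$ be admissible, $1\leq m<2$, and $\epsilon>0$.
There exist $T\in(0,\epsilon)$ and a solution $(\bm{x},\tau)\in C^\infty(\mathbb{T}\times[0,T))$ of \eqref{Eq} such that
\begin{equation}\label{Close}
\sup_{0\leq t<T}\|\bm{x}(t)-\bm{x}_0\|_{H^m}+\|\dot{\bm{x}}(0)-\bm{x}_1\|_{H^{m-1}}<\epsilon
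\end{equation}
and, as $t\uparrow T$,
\begin{equation}\label{Rate1}
\|\dot{\bm{x}}(t)\|_{L^p}=(T-t)^{-\frac14+\frac1{2p}+o(1)}\quad(2\leq p\leq\infty),\qquad
\|\tau(t)\|_{L^\infty}=(T-t)^{-1+o(1)}.
\end{equation}
Moreover,
\begin{equation}\label{Rate2}
\begin{aligned}
&\|\bm{x}''(t)\|_{L^2}=(T-t)^{o(1)}, &&\|\bm{x}''(t)\|_{H^1}=(T-t)^{-\frac12+o(1)},\\
&\|\bm{x}''(t)\|_{L^\infty}=(T-t)^{-\frac14+o(1)},\quad &&\|\dot{\bm{x}}'(t)\|_{L^\infty}=(T-t)^{-\frac34+o(1)}.
\end{aligned}
\end{equation}
\end{theorem}

\begin{remark}\ 
{\rm (1)} The conserved $L^2$ norm is thus the strongest Lebesgue norm of the velocity that must stay bounded.

\smallskip
{\rm (2)} For $m>\frac32$, \eqref{Close} keeps the string $C^1$-close to $\bm{x}_0$ up to the blow-up time.
No loop closes off and no kink forms. If $\bm{x}_0$ is embedded and $\epsilon$ is small, the string stays embedded.

\smallskip
{\rm (3)} The topology in \eqref{Close} is weaker than that of the well-posedness theory, and we do not claim that the blow-up is stable.
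Our solutions are not planar.
\end{remark}

Interpolation in \eqref{Rate2} shows that neither exponent in \eqref{Crit} can be lowered.
The angular velocity $\dot{\bm{x}}'$ is the analogue of the vorticity for the string \cite{TZN}, so \eqref{Rate2} also rules out a criterion of Beale--Kato--Majda type.

\begin{corollary}
There is a smooth solution of \eqref{Eq} with a finite maximal time $T$ such that
\[
\int_0^T\bigl(\|\bm{x}''(t)\|_{H^a}^p+\|\bm{x}''(t)\|_{L^\infty}^2+\|\dot{\bm{x}}'(t)\|_{L^\infty}\bigr)\dd t<\infty
\]
whenever $0\leq a\leq1$, $1\leq p<\infty$, and $ap<2$.
\end{corollary}

The mechanism is as follows. On a short straight part of the string we place small helical standing waves.
Each of them stores some slack, so this part moves like a chain of rigid rods tied together by loose joints.
When a joint becomes taut, it produces an elastic impact.
A light rod between two heavy ones produces a long train of impacts.
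This train amplifies, by a factor exponential in the number of impacts, two extremely small waves, which then become the next pair of joints.
The gain beats every power of the wave number, and for this reason the initial data can be smooth.
The wave number can be raised from pair to pair because the tension is small near a loose joint.
The waves are helical so that they generate no higher harmonics.

Let us describe earlier work. For a string with a free end, local solutions were constructed by Reeken \cite{R}, Preston \cite{P}, and Iguchi and Takayama \cite{IT2}.
Preston points out that one expects the velocity of a whip to become infinite, and McMillen and Goriely \cite{MG} study the crack in a different model, a tapered elastic rod.
For the closed string, Thess, Zikanov, and Nepomnyashchy \cite{TZN} found numerically a self-similar singularity in which a loop closes off and $\|\dot{\bm{x}}'\|_{L^\infty}\simeq(T-t)^{-1}$.
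By \eqref{Rate2}, our singularity is of another kind.

Several ideas in the proof come from other problems.
Amplification of high frequencies by a time-dependent wave speed goes back to Colombini, De Giorgi, and Spagnolo \cite{CDS}.
Ghisi and Gobbino \cite{GG1,GG2} obtain blow-up for a Kirchhoff equation with an external force by passing energy from mode to mode; billiards also appear in \cite{GG2}.
Cascades in which each layer amplifies the next were developed for the Euler equations by C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CM}; see also \cite{ABC}.
Counting impacts by means of a billiard in a wedge is classical; see Galperin \cite{G}.

\medskip
The paper is organized in the following way.
Section \ref{sec:Pre} collects estimates for the tension.
In Section \ref{sec:Packet}, we show that a helical packet is governed by an ordinary differential equation.
In Section \ref{sec:Red}, we construct the cascade for the resulting reduced system.
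In Section \ref{sec:Surg}, we realize it by solutions of \eqref{Eq} that are altered slightly at a sequence of times.
In Section \ref{sec:Proof}, we remove the alterations by a fixed point argument and prove Theorem \ref{Th}.

\medskip
\noindent
{\bf Notation}. \
We write $f\lesssim g$ for $f\leq Cg$, and $f\simeq g$ if also $g\lesssim f$.
For an interval $J$, $\Var_J$ denotes the total variation of $t\mapsto\log\tau(\cdot,t)\in L^\infty(J)$ over the time interval under consideration, including jumps.

\section{Preliminaries}\label{sec:Pre}
We work with the unit tangent $\bm{u}=\bm{x}'$, which has mean zero and satisfies
\begin{equation}\label{EqU}
\ddot{\bm{u}}=(\tau\bm{u})'',\qquad -\tau''+|\bm{u}'|^2\tau=|\dot{\bm{u}}|^2.
\end{equation}
We use two results of \cite{IT}.
First, admissible data in $H^m\times H^{m-1}$, $m\geq3$, with $\dot{\bm{u}}\not\equiv\bm{0}$ launch a unique solution in the same class, with $\tau>0$.
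Its existence time depends only on the $H^3\times H^2$ norm and on a lower bound for $\|\dot{\bm{u}}\|_{L^2}$ \cite[Theorem 1.1]{IT}.
Second, the Green's function $G(s,\xi)$ of $-\partial_s^2+|\bm{u}'|^2$ is symmetric and satisfies
\begin{equation}\label{Green}
0<G\leq C,\qquad|\partial_\xi G|\leq1,\qquad\int_{\mathbb{T}}G(s,\xi)|\bm{u}'(\xi)|^2\dd\xi=1
\end{equation}
with an absolute constant $C$ \cite[Section 2 and Lemma 4.1]{IT}.
Differentiation of \eqref{EqU} gives
\begin{equation}\label{Dtau}
\dot\tau(s)=\int_{\mathbb{T}}G(s,\xi)H(\xi)\dd\xi,\qquad
H=2\tau(\dot{\bm{u}}\cdot\bm{u}''-\bm{u}'\cdot\dot{\bm{u}}')+4\tau'\dot{\bm{u}}\cdot\bm{u}'.
\end{equation}

\begin{lemma}\label{lem:G}
{\rm (i)} $G(s,\xi)\tau(\xi)\leq G(\xi,\xi)\tau(s)$.

{\rm (ii)} $G(\xi,\xi)\leq|I|+\|\bm{u}'\|_{L^2(I)}^{-2}$ for every interval $I\ni\xi$.

{\rm (iii)} Let $J\not\ni s$ be an interval, and let $I_\pm\subset J$ be intervals at distance at least $d$ from $\partial J$ with $\|\bm{u}'\|^2_{L^2(I_\pm)}\geq g$.
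Then $G(s,\xi)\leq\frac{2}{dg}\sup_JG(s,\cdot)$ for $\xi$ between $I_-$ and $I_+$.
\end{lemma}

\begin{proof}
Part (i) is the maximum principle on $\mathbb{T}\setminus\{\xi\}$, and (ii) follows from \eqref{Green}.
In (iii), $G(s,\cdot)$ is positive and convex on $J$, so its slope on $I_\pm$ is at most $d^{-1}\sup_JG$ in modulus.
Hence $\int_{I_\pm}|\bm{u}'|^2G\leq2d^{-1}\sup_JG$.
The bound therefore holds at some point of each $I_\pm$, and by convexity between these points.
\end{proof}

Suppose that $\ddot w=(\tau w)''$ on an interval $J$ and that $w'$ and $\dot w$ vanish near $\partial J$.
Integration by parts shows that $E_r=\sum_{j\leq r}(\|\partial_s^j\dot w\|_{L^2(J)}^2+\|\sqrt\tau\partial_s^{j+1}w\|_{L^2(J)}^2)$ satisfies
\begin{equation}\label{Energy}
|\dot E_r|\leq\|\dot\tau/\tau\|_{L^\infty(J)}E_r+C_r\sqrt{E_r}\sum_{a\geq1,\ a+b\leq r+2}\|\partial_s^a\tau\,\partial_s^bw\|_{L^2(J)}.
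\end{equation}
For $w=\bm{u}$, the second equation in \eqref{EqU} and Moser's inequalities bound the last term by $C(1+E_r)$.
Here $C$ depends only on $r$, $J$, $\|(\bm{u}',\dot{\bm{u}})\|_{H^1(J)}$, and positive upper and lower bounds for $\tau$ on $J$.
By the usual argument with difference quotients, smoothness of $\bm{u}$ on such an interval persists.

The next lemma closes up a curve that has been slightly modified.

\begin{lemma}\label{lem:Close}
Let $\bm{u}_0=\bm{x}_0'$ take two non-parallel values in the interior of an arc $O$.
Let $|\bm{u}|=1$ and $\bm{u}\cdot\bm{v}=0$.
Assume that $\|\bm{v}\|_{L^2(O)}$ is bounded and that $\|\bm{u}-\bm{u}_0\|_{L^\infty(O)}$ and $D=|\int_{\mathbb{T}}\bm{u}|+|\int_{\mathbb{T}}\bm{v}|$ are small.
Then $(\bm{u},\bm{v})$ can be modified inside $O$, keeping both constraints, so that both means vanish.
The modification depends continuously on $(\bm{u},\bm{v})$, and its $H^r(O)$ norm is at most $C_rD\|(\bm{u},\bm{v})\|_{H^r(O)}$; for the first component the norm of $\bm{u}$ suffices.
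\end{lemma}

\begin{proof}
Choose $\Omega_1,\Omega_2,\Omega_3\in C_c^\infty(\operatorname{int}O;\mathfrak{so}(3))$ so that the vectors $\int\Omega_a\bm{u}_0$ form a basis, and put $\mathcal{R}_\zeta=\exp\sum\zeta_a\Omega_a$.
The inverse function theorem gives a unique small $\zeta$ with $\int\mathcal{R}_\zeta\bm{u}=\bm{0}$.
Replace $\bm{u}$ by $\mathcal{R}_\zeta\bm{u}$ and $\bm{v}$ by $\mathcal{R}_\zeta\bm{v}+(\eta\cdot\nabla_\zeta\mathcal{R}_\zeta)\bm{u}$, where $\eta\in\mathbb{R}^3$ makes the mean vanish.
Then $|\zeta|+|\eta|\lesssim D$.
\end{proof}

\section{Helical wave packets}\label{sec:Packet}
On a nearly straight part of the string we identify $\mathbb{R}^3$ with $\mathbb{R}\times\mathbb{C}$ and write
\begin{equation}\label{Graph}
\bm{u}=\bigl(\sqrt{1-|z|^2},z\bigr),\qquad\mbox{so that}\qquad\ddot z=(\tau z)''.
\end{equation}
Fix a real function $\phi\in C_c^\infty(-1,1)$ with $\|\phi\|_{L^2}=1$ and $\|\phi^{(r)}\|_{H^1}\leq C^{r+1}r!^{3/2}$.
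Given a point $s_0$, a wave number $k$, and a large number $\Gamma$, we put
\[
L=\Gamma/k,\qquad I=[s_0-2L,s_0+2L],\qquad\Phi(s)=L^{-1/2}\phi\bigl((s-s_0)/L\bigr)\mathrm{e}^{\mathrm{i}ks}.
\]
The point of the following proposition is that $\Var_I$ enters only polynomially, whereas \eqref{Energy} would lose $\exp(\Var_I)$.

\begin{proposition}\label{prop:Packet}
There is an absolute constant $C_*$ with the following property.
Let $K\geq C_*$, $K^{C_*}\leq\Gamma\leq\mathrm{e}^K$, $k\geq\Gamma^2$, and $\vartheta>0$.
Suppose that \eqref{EqU} and \eqref{Graph} hold for $|s-s_0|\leq1/K$ and $t_0\leq t\leq t_1$, where $\tau>0$ may have finitely many jumps in time, and that $z$ is supported there in the interior of $I$.
Let $q\not\equiv0$ be a real solution of $\ddot q=-k^2\tau(s_0,t)q$ with $(z,\dot z)=(q\Phi,\dot q\Phi)$ at $t_0$, and put $Q=|q|+\vartheta|\dot q|$. Assume that
\begin{equation}\label{Hyp}
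\begin{gathered}
t_1-t_0\leq K\vartheta,\qquad K^{-1}\leq k^2\vartheta^2\tau(s_0,t)\leq K,\qquad\Var_I\leq K,\\
kQ\leq K,\qquad Q(t')\leq KQ(t)\quad\mbox{for}\quad t'\leq t.
\end{gathered}
\end{equation}
Then $|\tau'|\leq K^6\tau(s_0,t)$ on $I$, and
\begin{equation}\label{Approx}
\begin{aligned}
\|\partial_s^j(\bm{u}-(1,0))-(0,(\mathrm{i}k)^jq\Phi)\|_{L^2(I)}&\leq\Gamma^{-1/2}k^jQ &&(j=0,1,2),\\
\vartheta\|\partial_s^j\dot{\bm{u}}-(0,(\mathrm{i}k)^j\dot q\Phi)\|_{L^2(I)}&\leq\Gamma^{-1/2}k^jQ &&(j=0,1).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
By Section \ref{sec:Pre}, $z$ is smooth in $s$. Take $\vartheta$ as the unit of time and put
\[
y=\frac{s-s_0}{L},\quad z=L^{-1/2}\mathrm{e}^{\mathrm{i}ks}A(y,t),\quad D=\mathrm{i}+\Gamma^{-1}\partial_y,\quad\beta=\frac{\tau}{\tau(s_0,t)},
\]
and $W=k^2\vartheta^2\tau(s_0,t)$.
With $\mathcal{N}(F)=|F|^2+(\operatorname{Re}\bar AF)^2/(L-|A|^2)$, the equations become
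\begin{equation}\label{Env}
\ddot A=WD^2(\beta A),\qquad\beta_{yy}=Lk^2\bigl(\beta\mathcal{N}(DA)-W^{-1}\mathcal{N}(\dot A)\bigr).
\end{equation}
No oscillating factor remains. Let $V(t)$ be $\Var_I$ up to time $t$, put $\rho=\mathrm{e}^{-V(t)/K}\in[\mathrm{e}^{-1},1]$, and define
\[
\|f\|_\rho=\sum_{0\leq r\leq2K}\frac{\rho^r}{r!^2}\|\partial_y^rf\|_{H^1(-2,2)},\qquad X=\|A\|_\rho+\|DA\|_\rho+\|\dot A\|_\rho.
\]
Leibniz' rule gives $\|fg\|_\rho\lesssim\|f\|_\rho\|g\|_\rho$, and shifting $r$ by one changes the weight by at most a factor $CK^2$.
Initially $X\lesssim Q$. We argue by continuity under the assumption $X\leq KQ$.

Then $X\leq K^2/k$ and $X^2\ll L$, so \eqref{Env} gives $\|\beta_{yy}\|_\rho\lesssim K^5L\|\beta\|_\rho$.
Since $\beta$ is positive and affine for $2\leq|y|\leq1/(KL)$, we have $\mp\beta_y(\pm2)\lesssim KL\beta(\pm2)$.
Together with $\beta(0)=1$, this yields
\begin{equation}\label{Beta}
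\|\beta-1\|_\rho+\|\beta_y\|_\rho+\|\beta_{yy}\|_\rho\lesssim K^5L\leq K^5\Gamma^{-1},
\end{equation}
and hence the bound for $\tau'$.

We first treat the orders $K\leq r\leq2K$. The function $f=\partial_y^jA$ satisfies $\ddot f=WD(\beta Df)+WF_j$ with
\[
F_j=D[\partial_y^j,\beta]DA+\partial_y^j(\Gamma^{-1}\beta_yDA+\Gamma^{-2}\beta_{yy}A).
\]
This expression contains at most $j$ derivatives of $DA$, $A$, $\beta_y$, and $\beta_{yy}$. By \eqref{Beta},
\[
\sum_{r\leq2K}\frac{\rho^r}{r!^2}\|(F_r,F_{r+1})\|_{L^2}\leq K^C\Gamma^{-1}X.
\]
As $D$ is skew-symmetric, $\mathcal{E}_r^2=\sum_{j=r}^{r+1}(W^{-1}\|\partial_y^j\dot A\|_{L^2}^2+\|\sqrt\beta\partial_y^jDA\|_{L^2}^2)$ satisfies
\[
\mathrm{d}(\mathrm{e}^{-V}\mathcal{E}_r)\leq\mathrm{e}^{-V}\sqrt W\|(F_r,F_{r+1})\|_{L^2}\dd t.
\]
For $r\geq K$ the factor $\rho^r\mathrm{e}^V$ is non-increasing, so we may replace $\mathrm{e}^{-V}$ by $\rho^r$.
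These orders contribute at most $\mathrm{e}^{-K}\leq\Gamma^{-1}$ to $\|\phi\|_\rho+\|D\phi\|_\rho$.
We sum over $r$, integrate in time using $Q(t')\leq KQ(t)$, and recover $A$ by integrating $\dot A$.
It follows that these orders contribute at most $K^C\Gamma^{-1}Q$ to $X$.

For the orders $r<K$ we use the equation
\[
(\partial_t^2+W)(A-q\phi)=W\bigl(D^2((\beta-1)A)+2\mathrm{i}\Gamma^{-1}A_y+\Gamma^{-2}A_{yy}\bigr).
\]
These orders of the right-hand side are bounded by $K^C\Gamma^{-1}X$.
To estimate the propagator, let $\ddot b+Wb=0$, $\bm{q}=(q,\dot q)$, and $(b,\dot b)=c_1\bm{q}+c_2\bm{q}^\perp/|\bm{q}|^2$.
Then $c_2$ is the constant Wronskian, and $|\dot c_1|\lesssim K|c_2|/|\bm{q}|^2$.
By \eqref{Hyp}, the propagator from $t'$ to $t\geq t'$ has norm at most $K^CQ(t)/Q(t')$.
Duhamel's formula and the previous step now give
\[
\|A-q\phi\|_\rho+\|DA-\mathrm{i}q\phi\|_\rho+\|\dot A-\dot q\phi\|_\rho\leq K^C\Gamma^{-1}Q.
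\]
For large $C_*$ this implies $X\lesssim Q$, which closes the argument.
It also implies \eqref{Approx}, because the first component of $\bm{u}-(1,0)$ is quadratic in $z$ and $|z|\lesssim K(k\Gamma)^{-1/2}$.
\end{proof}

\section{Reduced system}\label{sec:Red}
\subsection{Formulation}
Let $\nu_0$ be a large even integer. Throughout, $n\geq\nu_0$ is an integer and $\nu\geq\nu_0$ is even.
Choose integers $N_n\in[\mathrm{e}^{n^2},\mathrm{e}^{n^2}+2]$ of the same parity as $n$, and put
\[
\kappa_n=\mathrm{e}^{-n^3},\quad\delta_\nu=\mathrm{e}^{-\nu^{9/2}},\quad\alpha_\nu=\mathrm{e}^{-\nu^4},\quad\alpha_{\nu+1}=\tfrac12,\quad\gamma_n=\frac{\pi}{N_n+\alpha_n},
\]
\[
\lambda_{\nu_0}=\exp(\nu_0^{11/2}),\qquad\lambda_{\nu+1}=\kappa_\nu^2\delta_\nu^{-1/2}\lambda_\nu,\qquad\lambda_{\nu+2}=\kappa_\nu\lambda_{\nu+1}.
\]
Thus $\log\lambda_n\simeq n^{11/2}$.
We write $f\lessapprox g$ for $f\leq\mathrm{e}^{C\nu^2}g$, and $f\approx g$ if also $g\lessapprox f$.
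For example, $N_{\nu+1}\approx2^\nu\approx1$ and $\kappa_{\nu+2}\approx\kappa_\nu$, whereas $f\lessapprox\kappa_\nu g$ implies $f\ll g$.
The symbol $o(1)$ refers to $\nu\to\infty$ and is uniform in $\nu_0\leq\nu$.

\medskip\noindent
{\bf Joints}. \
The centers of the packets are called {\it joints}.
{\it Cell} $n$ consists of two joints $l_n$ and $r_n=l_n+m_n$, with wave numbers $\kappa_n\lambda_n$ and $\lambda_n$, respectively.
There are also two {\it initial walls} $r_{\nu_0-1}$ and $l_{\nu_0-2}$, with wave number $\lambda_{\nu_0}$.
The wave number of a joint $i$ is denoted by $k_i$.
We put $l_\nu=2^{-\nu}$, $l_{\nu_0-2}=2^{2-\nu_0}$, and $r_{\nu-1}=-\delta_\nu$, so that
\[
r_{\nu-1}<l_{\nu+1}<r_{\nu+1}<0<l_{\nu+2}<r_{\nu+2}<l_\nu<r_\nu<l_{\nu-2}.
\]
The reduced masses $\mu_l,\mu_r$ of cell $n$ are defined by
\[
\Bigl(\frac1{\mu_l},\frac1{\mu_r}\Bigr)=
\begin{cases}
\bigl(\frac1{m_n}+\frac1{l_n-r_{n+1}},\ \frac1{m_n}+\frac1{l_{n-2}-r_n}\bigr)&\mbox{for even }n,\\[1ex]
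\bigl(\frac1{m_n}+\frac1{l_n-r_{n-2}},\ \frac1{m_n}\bigr)&\mbox{for odd }n.
\end{cases}
\]
The length $m_n$ is determined by $\sqrt{\mu_l\mu_r}=m_n\cos\gamma_n$.
Then $\mu_l\simeq\mu_r\simeq m_n$, $m_\nu\simeq2^{-\nu}N_\nu^{-2}$, and $m_{\nu+1}\simeq\delta_\nu N_{\nu+1}^{-2}$.

\medskip\noindent
{\bf Equations}. \
We shall define times $0=t_{\nu_0}<t_{\nu_0+1}<\cdots$.
Cell $n+1$ is born at $t_n$, so that the initial walls and the cells up to $n+1$ are present during $[t_n,t_{n+1})$.
Each present joint carries an amplitude $q_i$ and a tension $\tau_i>0$. We put
\[
S_i=\tfrac12q_i^2,\qquad g_i=k_i^2q_i^2,\qquad h_i=\dot q_i^2.
\]
The quantity $S_i$ is the slack stored in the joint. The reduced system is
\begin{equation}\label{Red}
\ddot q_i=-k_i^2\tau_iq_i,\qquad\ddot S_i=h_i-g_i\tau_i=\sum_{i'\sim i}\frac{\tau_i-\tau_{i'}}{|i-i'|}+e_i.
\end{equation}
The sum runs over the two neighbors of $i$ among the present joints and two fixed end points $\pm s_*$, $0<s_*<1$.
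The values $0<\tau_{\pm s_*}(t)\leq C_0$ and the errors $e_i(t)$ are arbitrary measurable functions, subject to \eqref{Err} below.

A {\it collision} of cell $n$ is a zero of $q_{l_n}$ or $q_{r_n}$ after $t_n$.
We let $t_{\nu+1}$ be the first time after collision $N_\nu-2$ of cell $\nu$ at which the two slacks of cell $\nu+1$ coincide.
Likewise, $t_{\nu+2}$ is the first time after collision $N_\nu$ of cell $\nu$ at which those of cell $\nu+2$ coincide.
We call $[t_\nu,t_{\nu+2})$ {\it stage} $\nu$, and put
\[
\sigma_n=S_{r_n}(t_n),\quad U_n=-\dot S_{r_n}(t_n),\quad\vartheta_n=\frac{\sigma_n}{U_n},\quad R_\nu=\lambda_\nu^2\sigma_\nu,\quad B_\nu=(\lambda_\nu\vartheta_\nu)^{-2}.
\]
For a joint $i$, the symbols $R_i,B_i,U_i,\vartheta_i$ denote these quantities for the first stage in which $i$ is present. We require
\begin{equation}\label{Err}
|e_i|\leq R_i^{-100}B_i.
\end{equation}
At $t=0$ all $q_i$ are positive.
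Cell $\nu_0$ has $S_l=S_r$, $\dot S_l=0$, $R_{\nu_0}=\exp(\nu_0^5)$, $U_{\nu_0}>0$, and $B_{\nu_0}=1$.
The initial walls have $S_i=R_{\nu_0}^9\sigma_{\nu_0}$ and $\dot S_i=U_{\nu_0}/\alpha_{\nu_0}$.

\medskip\noindent
{\bf Birth of cell $n+1$}. \
Let $\mu_{(c)}$ be the mass $\mu_r$ of cell $n$ for odd $c$, and its mass $\mu_l$ for even $c$.
The predicted speed, impulse, and time of collision $c\in\{1,\dots,N_n\}$ of cell $n$ are
\begin{equation}\label{Ideal}
\begin{gathered}
v_c=\sqrt{\frac{\mu_r}{\mu_{(c)}}}\,\frac{\sin c\gamma_n}{\sin\gamma_n}\,U_n,\qquad p_c=2\mu_{(c)}v_c,\\
T_c=t_n+\vartheta_n\Bigl(1+\sqrt{\frac{\mu_l}{\mu_r}}\,\frac{\sin(c-1)\gamma_n}{\sin c\gamma_n}\Bigr).
\end{gathered}
\end{equation}
We have $v_c\approx U_n$ and $T_c-T_{c-1}\approx\vartheta_n$, with one exception.
The last collision of an even cell is grazing: for it $v_c\simeq\alpha_nU_n$ and $T_c-T_{c-1}\simeq\vartheta_n/\alpha_n$.

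Cell $n+1$ lies between a joint $j$ of cell $n$ and an older joint $o$. With $p=m_nU_n$, we use the following data.
\[
\begin{array}{c|cccccc}
 & j & o & \chi & \mathcal{C} & w_r & w_l\\ \hline
n\mbox{ even} & l_n & r_{n-1} & \delta_n & \{2,4,\dots,N_n-4\} & \kappa_np & \kappa_n\delta_np\\
n\mbox{ odd} & r_n & l_{n-1} & 1 & \{1,3,\dots,N_n\} & \kappa_np & \kappa_n^2p
\end{array}
\]
Let $l,r$ be the joints of cell $n+1$, and put $\chi_i=|i-o|/|j-o|$ for $i=l,r$. For $n\in\{\nu,\nu+1\}$ we have
\begin{equation}\label{Rel}
\chi_i\approx\chi,\quad k_r^2\chi\approx\kappa_\nu^2k_j^2,\quad k_l\approx\kappa_\nu k_r,\quad\chi p\approx\delta_\nu U_n,\quad w_l\lessapprox\kappa_\nu w_r.
\end{equation}
Put $c_*=\max\mathcal{C}$, and define positive numbers $a_{i,c}$, $c\in\mathcal{C}$, by
\begin{equation}\label{Seed}
a_{i,c+2}=k_i^2\chi_ip_c(T_{c+2}-T_c)a_{i,c},\qquad k_i^2\chi_ip_{c_*}a_{i,c_*}=k_i\sqrt\chi\,w_i.
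\end{equation}
The joint $i$ is born with $q_i=a_{i,\min\mathcal{C}}$ and $\dot q_i=0$.
This amplitude is a continuous function of $(\sigma_n,U_n)$.

\begin{proposition}\label{prop:Red}
Let $\nu_0$ be large in terms of $s_*$ and $C_0$. Then all the times $t_n$ exist, $U_n>0$, and the following hold.

{\rm (a)} $\log R_\nu\simeq\nu^5$, $R_{\nu+2}=\mathrm{e}^{O(\nu^4)}R_\nu$, $U_{\nu+2}\approx\alpha_\nu U_\nu$, $t_{\nu+2}-t_\nu\approx\vartheta_\nu/\alpha_\nu$, and
\[
\vartheta_{\nu+2}=\delta_\nu\mathrm{e}^{O(\nu^4)}\vartheta_\nu,\qquad B_{\nu+2}=\delta_\nu^{-1}\mathrm{e}^{O(\nu^4)}B_\nu.
\]

{\rm (b)} With $Q_i=|q_i|+\vartheta_i|\dot q_i|$, every joint satisfies
\[
R_i^{-30}\leq\tau_i/B_i\leq R_i^3,\qquad k_iQ_i\leq R_i^6,\qquad Q_i(t')\leq R_i^CQ_i(t)\quad(t'\leq t).
\]

{\rm (c)} For a joint of cell $n$, $g_i\leq R_i^{1+o(1)}$ and $q_i$ has at most $2N_n$ zeros.
If $n>\nu_0$, at most $N_{n-1}$ of them precede $t_n$, and $q_i\leq R_i^{-N_{n-1}/3}$ at birth.

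{\rm (d)} The joints of cells $\nu$ and $\nu+1$ satisfy $S_i=R_\nu^{o(1)}\sigma_\nu$ and $\dot S_i=R_\nu^{o(1)}U_\nu$ for $t\geq t_{\nu+2}$.
At the initial walls, $g_i$ is increasing, $g_i=(2+o(1))R_{\nu_0}^{10}$ as $\nu_0\to\infty$, and $\tau_i\leq1$.
\end{proposition}

A solution given only up to some time can be continued with $e_i=0$ and $\tau_{\pm s_*}=C_0$.
The proposition therefore applies to such solutions too.

\subsection{Collisions}
We prove Proposition \ref{prop:Red} by induction over the stages.
Fix $\nu$ and write $R,\kappa,\delta,\alpha$ for $R_\nu,\kappa_\nu,\delta_\nu,\alpha_\nu$.
System \eqref{Red} is unchanged if we measure $t,S,k^2,\tau$ in the units $\vartheta_\nu,\sigma_\nu,\sigma_\nu^{-1},RB_\nu$, and we do so.
Then $\sigma_\nu=U_\nu=1$.

The joints of cells $\nu,\nu+1,\nu+2$ are called {\it active}, and the older ones {\it retired}.
The innermost retired joints are $\omega_-=r_{\nu-1}$ and $\omega_+=l_{\nu-2}$.
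Note that $\log R\approx1$ and $\mathrm{e}^{O(\nu^{9/2})}=R^{o(1)}$.
So, for the active joints and $\omega_\pm$, mutual distances are $R^{o(1)}$, $k_i^2=R^{1+o(1)}$, and $|e_i|\leq R^{-50}$.
These errors are far below every term with which they are compared, and we omit them from the formulas.

We make the following provisional assumptions, which will be recovered with room to spare.
\begin{itemize}
\item[(P)] At each retired joint, $\dot S_i$ stays within a factor $2$ of its positive value at retirement.
The time elapsed in the stage, and $|\dot S_i|$ and $\int\tau_i\dd t$ for the active joints, are at most $R^{1/20}$.
\end{itemize}
A joint is {\it open} when $S_i\geq R^{-1/4}$. By \eqref{Red}, an open joint satisfies
\begin{equation}\label{Open}
\tau_i\leq\frac1{g_i}\Bigl(h_i+\sum_{i'\sim i}\frac{\tau_{i'}}{|i-i'|}\Bigr)\leq\frac{\dot S_i^2}{4k_i^2S_i^2}+R^{-2/3}\sum_{i'\sim i}\tau_{i'}.
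\end{equation}
The same holds for every retired joint, with $R_i$ in place of $R$.
Since $B_\nu$ increases with $\nu$, the first term on the right is then at most $R^{-1+o(1)}$, and so is $\tau_{\pm s_*}$.
By the maximum principle, the tensions beyond $\omega_\pm$ are at most $R^{-1+o(1)}+\tau_{\omega_\pm}$.
The previous stage will give $S_{\omega_-}/\dot S_{\omega_-}\gtrapprox\vartheta_{\nu-2}$, and $(\lambda_{\nu+1}\vartheta_\nu)^2/(\lambda_{\nu-1}\vartheta_{\nu-2})^2=\delta\mathrm{e}^{O(\nu^4)}$ by (a). Hence
\begin{equation}\label{Wall}
\tau_{\omega_-}\leq\delta^{1/2}(\lambda_{\nu+1}\vartheta_\nu)^{-2}+R^{-1/2}\tau_{l_{\nu+1}},\qquad
\tau_{\omega_+}\leq R^{-1+o(1)}+R^{-1/2}\tau_{r_\nu}.
\end{equation}
For $\nu=\nu_0$ this follows directly from the initial conditions.
From (P), \eqref{Open}, and \eqref{Wall} we obtain
\begin{equation}\label{Imp}
\int_{\{i\ \mathrm{open}\}}\tau_i\dd t\leq R^{-1/3}\quad\mbox{for the active joints and for }\omega_\pm.
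\end{equation}
The next lemma describes a joint that is not open.

\begin{lemma}\label{lem:Impact}
Let $\ddot q=-k^2\tau q$, $\tau\geq0$, $S=\frac12q^2$, and $\ddot S=\tau/\mu-F$ on an interval. Put
\[
y=\sqrt\mu\,kq,\qquad v=\frac{|\dot y|\sqrt{1+y^2}}{\mu k^2},\qquad\mbox{so that}\qquad|\dot S|=\frac{v|y|}{\sqrt{1+y^2}}.
\]
If $v=v_0>0$ initially and $\int|F|\dd t\leq v_0/2$, then $|v-v_0|\leq\int|F|\dd t$ and $q$ is strictly monotone.
If moreover $|y(t_*)|\leq1$, then
\[
\int|t-t_*|\tau\dd t\lesssim k^{-2}\log(2+\max|y|).
\]
\end{lemma}

\begin{proof}
We have $v^2=\dot S^2+\dot q^2/(\mu k^2)$ and hence $v\dot v=-F\dot S$. This gives the first claims.
Next, $|t-t_*|\lesssim(1+y^2)/(\mu k^2v_0)$ and $\tau=\mu(\dot q^2+F)/(1+y^2)$.
Thus the integral is at most $C(k^2v_0)^{-1}\int(\dot q^2+|F|)\dd t$, and $\dot q^2\dd t=v(1+y^2)^{-1/2}|\mathrm{d}y|$.
\end{proof}

For the joints of cell $n\in\{\nu,\nu+1\}$ we write \eqref{Red} as
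\begin{equation}\label{Cell}
\ddot S_l=\frac{\tau_l}{\mu_l}-\frac{\tau_r}{m_n}-f_l,\qquad\ddot S_r=\frac{\tau_r}{\mu_r}-\frac{\tau_l}{m_n}-f_r.
\end{equation}

\begin{lemma}\label{lem:Run}
Suppose that $\sigma_n,U_n=R^{o(1)}$ and $|\dot S_l(t_n)|\leq\delta^{1/2}U_n$.
As long as $\int_{t_n}^t(|f_l|+|f_r|)\leq\delta^{1/2}U_n$, the joints $r$ and $l$ collide alternately, starting with $r$.
They are open except for a time $R^{-1/4+o(1)}$ around each of their collisions.
The speeds, impulses, and spacings of the collisions agree with \eqref{Ideal} up to factors $1+O(\delta^{1/4})$.
After collision $N_n$, the joint that has just collided has $\dot S\simeq\alpha_nU_n$, and the other one has $\dot S\simeq U_n$.
\end{lemma}

\begin{proof}
Put $Y_i=\sqrt{\mu_i}S_i$ and $\gamma=\gamma_n$.
While both joints are open, $\dot S_l$ and $\dot S_r$ are constant up to $O(\delta^{1/2}U_n)$, by \eqref{Imp}.
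Suppose that $S_i$ falls to $R^{-1/4}$ with speed $v\geq\delta^{1/4}U_n$, while its partner $i'$ has $S_{i'}\gtrapprox\sigma_n$.
Apply Lemma \ref{lem:Impact} with $\mu=\mu_i$ and $F=\tau_{i'}/m_n+f_i$.
It shows that $q_i$ crosses zero once, and that the joint reopens after a time $R^{-1/4+o(1)}$ with speed $v+O(\delta^{1/2}U_n)$.
By \eqref{Cell}, up to errors of this size, the impulse $\int\tau_i\dd t$ is $2\mu_iv$ and
\[
(\dot Y_i,\dot Y_{i'})\longmapsto(-\dot Y_i,\ \dot Y_{i'}+2\cos\gamma\,\dot Y_i).
\]
Without errors, the two coordinates before collision $c$ are therefore affine functions $y_c$ and $-y_{c-1}$ of $t$, where
\[
y_{c+1}=2\cos\gamma\,y_c-y_{c-1},\qquad y_0=-\sqrt{\mu_l}\,\sigma_n,\qquad y_1=\sqrt{\mu_r}\bigl(\sigma_n-U_n(t-t_n)\bigr).
\]
Thus $y_c\sin\gamma=y_1\sin c\gamma-y_0\sin(c-1)\gamma$.
This gives \eqref{Ideal} and the final velocities, since $N_n\gamma<\pi<(N_n+1)\gamma$.
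It also gives $-y_{c-1}(T_c)=\sqrt{\mu_l}\sigma_n\sin\gamma/\sin c\gamma$, so the partner is open as assumed.

The recursion magnifies each error by at most $C/\sin\gamma\approx1$, and there are $N_n\approx1$ collisions.
So the accumulated errors are $\lessapprox\delta^{1/2}U_n$ in $\dot S$ and $\lessapprox\delta^{1/2}U_n(\vartheta_n+t-t_n)$ in $S$.
As $\delta$ is smaller than any fixed power of $\alpha$, the lemma follows by induction on $c$.
\end{proof}

\subsection{Amplification of the next cell}
Let $n\in\{\nu,\nu+1\}$ and $t_n\leq t<t_{n+1}$. In this subsection $l,r$ are the joints of cell $n+1$.
Let $\mathcal{G}$ be the Dirichlet Green's function of $-\partial_s^2$ between $j$ and $o$, evaluated at $l$ and $r$.
The entries and eigenvalues of this matrix are $\approx\chi$, and \eqref{Red} gives
\begin{equation}\label{Rep}
\tau_i=\chi_i\tau_j+(1-\chi_i)\tau_o+\sum_{i'=l,r}\mathcal{G}_{ii'}\ddot S_{i'}\qquad(i=l,r).
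\end{equation}
The energy $\mathcal{E}=\sum h_i/k_i^2+\sum\mathcal{G}_{ii'}\dot S_i\dot S_{i'}$ vanishes at birth and satisfies
$\dot{\mathcal{E}}=-2\sum(\chi_i\tau_j+(1-\chi_i)\tau_o)\dot S_i$.
Hence $\sqrt{\chi\mathcal{E}}\lessapprox\int(\chi\tau_j+\tau_o)$. Integrating \eqref{Rep}, we get
\begin{equation}\label{Back}
\int_{t_n}^t(\tau_l+\tau_r)\lessapprox\int_{t_n}^t(\chi\tau_j+\tau_o).
\end{equation}
This bounds the reaction of the new cell on cell $n$, whatever its amplitudes are.

\begin{lemma}\label{lem:Amp}
Suppose that Lemma \ref{lem:Run} applies to cell $n$ until the time $R^{-1/5}$ after collision $c_*$, and that until then
\begin{equation}\label{Quiet}
\tau_o\leq\delta^{1/2}(k_r\vartheta_n)^{-2}+R^{-1/2}(\tau_l+\tau_r).
\end{equation}
At that time $l$ and $r$ are open, and $\dot S_i\approx w_i$.
Until then, $q_i$ has at most $N_n$ zeros, $k_iQ_i\leq R^{1+o(1)}$, and $Q_i(t')\leq R^CQ_i(t)$ for $t'\leq t$.
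\end{lemma}

\begin{proof}
{\bf One impact}.
Cut the time interval at the midpoints between consecutive collisions $c\in\mathcal{C}$.
On the piece containing collision $c$, measure time from that collision. Over this piece,
\begin{equation}\label{Mom}
\int\tau_j\dd t=p_c(1+O(\delta^{1/4})),\qquad\int|t|\tau_j\dd t\lessapprox k_j^{-2}.
\end{equation}
Where $j$ is not open, the second bound is Lemma \ref{lem:Impact}.
Where it is open, we use the first inequality in \eqref{Open}, together with $S_j\approx U_n|t|$, $|\dot S_j|\lessapprox U_n$, and $\int\sum_{i'\sim j}\tau_{i'}/|j-i'|\lessapprox U_n$.

Let $a_i+b_it$ be the tangent to $q_i$ at the left end $-d$ of the piece.
We assume inductively that $|a_i|\simeq a_{i,c}$ and $|b_i|d\leq\frac23|a_i|$.
Put $P_i(t)=k_i^2\int_{-d}^t\tau_i$ and $\bar P_i=k_i^2\chi p=R^{1+o(1)}$. By \eqref{Back}, $P_i\lessapprox\bar P_i$.
Suppose that, up to time $t$,
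\begin{equation}\label{Small}
k_r^2\int_{-d}^t|t'|(\tau_l+\tau_r)\dd t'\leq\kappa.
\end{equation}
Consider the integral equation $q_i(t)=a_i+b_it-k_i^2\int_{-d}^t(t-t')\tau_iq_i\dd t'$.
For $t\leq0$ we have $|t-t'|,|t|\leq|t'|$, and hence
\[
q_i=a_i+b_it+O(\kappa a_i),\qquad t\dot q_i=O(a_i).
\]
For $t\geq0$ we insert $q_i(t')=q_i(0)+O(t'\sup|\dot q_i|)$ and obtain
\begin{equation}\label{Lin}
\dot q_i=b_i-P_i(t)a_i+O\bigl(\kappa(|b_i|+P_i(t)|a_i|)\bigr).
\end{equation}
Put $\Theta=k_r^2\chi\sum_ia_i^2(1+\bar P_it_+)^2$. The last estimates give
\[
k_r^2\chi(q_i^2+t^2\dot q_i^2)\lessapprox\Theta,\qquad|\dot S_i|\lessapprox\Theta p.
\]
By \eqref{Seed}, $k_r^2\chi a_{i,c_*}^2\approx(k_rw_i/k_ip)^2\lessapprox\kappa^2$.
Therefore $\Theta\lessapprox\kappa^2$ on the whole piece if $c<c_*$, and for $t\leq\theta_r$ if $c=c_*$, where
\[
\theta_i=\kappa/(k_i^2\chi w_i)=R^{-1+o(1)},\qquad\theta_r<\theta_l.
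\]
Multiply \eqref{Rep} by $|t|$ and integrate, treating $\ddot S$ by parts.
By \eqref{Rel}, \eqref{Quiet}, and \eqref{Mom}, the left-hand side of \eqref{Small} is $\lessapprox\kappa^2+\Theta$.
So \eqref{Small} persists on these ranges. Integrating \eqref{Rep} without the weight, we find there that
\begin{equation}\label{Kick}
P_i(t)=k_i^2\chi_i\Bigl(\int_{-d}^t\tau_j+O(\kappa^{3/2}p)\Bigr).
\end{equation}
In particular $P_i(0)\approx\bar P_i$, so $q_i$ has no zero for $t\leq0$ and is monotone for $t\geq0$.
Moreover $Q_i=R^{O(1)}a_{i,c}$.

If $c<c_*$, then at the right end of the piece $\dot q_i=-k_i^2\chi_ip_ca_i(1+O(\kappa))$ and
\[
q_i=q_i(0)+t\dot q_i+k_i^2\int_0^tt'\tau_iq_i\dd t'=t\dot q_i(1+O(\kappa)).
\]
Thus $|a_i|$ obeys the recursion \eqref{Seed} up to factors $1+O(\kappa)$, and $|b_i|d=(\frac12+O(\kappa))|a_i|$ on the next piece.
Since $N_n\kappa\ll1$, the induction closes.

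\medskip
{\bf Opening of the joints}.
Let $c=c_*$. By \eqref{Mom} and \eqref{Rel},
\begin{equation}\label{Tail}
\int_{t\geq\theta_r}\tau_j\lessapprox\kappa w_r,\qquad\int_{t\geq\theta_l}\tau_j\lessapprox\kappa w_l.
\end{equation}
So \eqref{Lin}, \eqref{Kick}, and \eqref{Seed} give $|\dot q_i(\theta_r)|\simeq k_i\sqrt\chi\,w_i$ for $i=l,r$.
By \eqref{Rep} and \eqref{Red}, respectively,
\begin{align*}
\ddot S_r&=\tau_r/\mathcal{G}_{rr}-F_r,&|F_r|&\lessapprox\tau_j+\tau_o/\chi+|\ddot S_l|,\\
\ddot S_l&=\tau_l/\mu-F_l,&|F_l|&\lessapprox\tau_j+(\tau_o+\tau_r)/\chi,
\end{align*}
with a constant $\mu\approx\chi$. Assume provisionally that $\int_{\theta_r}^t|\ddot S_l|\leq\kappa^{1/2}w_r$.
Then Lemma \ref{lem:Impact} applies to $r$ from $t_*=\theta_r$ with $v_0\approx w_r$. It gives
\[
\int_{t\geq\theta_r}\tau_r\lessapprox\chi w_r,\qquad\int_{t\geq\theta_r}t\tau_r\lessapprox k_r^{-2}.
\]
On $[\theta_r,\theta_l]$ we use $\tau_l\leq\mu(h_l+|F_l|)$. As long as $|\dot q_l|\leq2|\dot q_l(\theta_r)|$, we have on this interval
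\[
\int h_l\lessapprox\kappa w_l,\qquad\chi g_l\lessapprox\kappa^2,\qquad\int\tau_l\lessapprox\chi w_r,\qquad k_l^2\int t\tau_l\lessapprox\kappa^2.
\]
Hence $\int|\ddot q_l|\lesssim k_l^2\int\tau_l(|a_l|+t|\dot q_l(\theta_r)|)\lessapprox\kappa|\dot q_l(\theta_r)|$, so that $\dot q_l$ is almost constant there.
Also $\int|\ddot S_l|\leq\int(h_l+g_l\tau_l)\lessapprox\kappa w_r$.

After $\theta_l$, \eqref{Tail} and the moment bound for $\tau_r$ give $\int|F_l|\lessapprox\kappa w_l+(\chi k_r^2\theta_l)^{-1}\lessapprox\kappa w_l$.
So Lemma \ref{lem:Impact} applies to $l$ with $v_0\approx w_l$.
Since $\ddot S_l\geq-|F_l|$, it gives $\int_{t\geq\theta_l}|\ddot S_l|\lessapprox w_l\lessapprox\kappa w_r$.
This recovers the provisional bound.
Both $q_i$ remain monotone with $v\approx w_i=R^{o(1)}$, and all the claims follow.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Red}}
We follow stage $\nu$, assuming inductively that $|\dot S_{l_\nu}(t_\nu)|\leq\delta^{1/2}$. Put $N=N_\nu$.

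\medskip\noindent
{\bf Cell $\nu$ amplifies cell $\nu+1$}. \
Before $t_{\nu+1}$, the terms $f_l,f_r$ of cell $\nu$ are $\approx\tau_{r_{\nu+1}}$ and $\approx\tau_{\omega_+}$.
By \eqref{Back} and \eqref{Imp}, their integrals are $\lessapprox\delta$ as long as Lemma \ref{lem:Run} applies, so it continues to apply.
Condition \eqref{Quiet} is \eqref{Wall}.
By Lemma \ref{lem:Amp}, the joints $r_{\nu+1}$ and $l_{\nu+1}$ open after collision $N-4$, with speeds $\approx\kappa$ and $\approx\kappa\delta$.

At collision $N-2$ their slacks are $\approx\kappa$ and $\approx\kappa\delta$.
By \eqref{Red} and \eqref{Imp}, this collision lowers $\dot S_{r_{\nu+1}}$ by an amount $\approx1$ and changes $\dot S_{l_{\nu+1}}$ by at most $R^{-1/3+o(1)}$.
Hence $t_{\nu+1}$ occurs a time $\approx\kappa$ later, and
\[
U_{\nu+1}\approx1,\qquad\sigma_{\nu+1}\approx\vartheta_{\nu+1}\approx\kappa\delta,\qquad\dot S_{l_{\nu+1}}(t_{\nu+1})\approx\kappa\delta.
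\]

\medskip\noindent
{\bf Cell $\nu+1$ amplifies cell $\nu+2$}. \
The predicted collisions of cell $\nu+1$ take a time $\approx\kappa\delta$.
For this cell, $|f_l|+|f_r|\lessapprox\tau_{\omega_-}/\delta+\tau_{r_{\nu+1}}+\tau_{l_{\nu+2}}$.
Since $m_{\nu+1}\approx\delta$, \eqref{Back} shows that the integral of this sum, and that of $\tau_{r_{\nu+2}}$, are $\lessapprox\delta$.
So Lemma \ref{lem:Run} applies throughout, and the velocities $\dot S$ of cell $\nu$ change by $\lessapprox\delta$.
In particular $S_{l_\nu}\approx\kappa$ and $S_{r_\nu}\approx1$ during this time.
For $o=l_\nu$ we have
\[
(\lambda_{\nu+2}\vartheta_{\nu+1})^2\frac{\dot S_o^2}{k_o^2S_o^2}\approx\frac{\kappa^6\delta^{-1}\cdot\kappa^2\delta^2}{\kappa^2\cdot\kappa^2}=\kappa^4\delta.
\]
Thus \eqref{Open}, applied to $l_\nu$ and $r_\nu$, and \eqref{Wall} yield \eqref{Quiet}.
By Lemmas \ref{lem:Run} and \ref{lem:Amp}, both joints of cell $\nu+1$ end up opening with speed $\approx1$.
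The joints $r_{\nu+2}$ and $l_{\nu+2}$ open with speeds $\approx\kappa\delta$ and $\approx\kappa^2\delta$.

\medskip\noindent
{\bf The grazing collision}. \
By \eqref{Imp}, these four joints keep their speeds until $l_\nu$ closes again.
Lemma \ref{lem:Run} remains valid for cell $\nu$ until then.
So collision $N-1$ takes place, and $l_\nu$ closes after a time $\approx1/\alpha$ with speed $\simeq\alpha$.
We apply Lemma \ref{lem:Impact} with $1/\mu=1/m_\nu+1/(l_\nu-r_{\nu+2})$.
The joint $l_\nu$ reopens with speed $\simeq\alpha$, the impulse is $\simeq m_\nu\alpha$, and $r_\nu$ keeps opening with speed $\simeq1$.

This impulse lowers $\dot S_{r_{\nu+2}}$ by an amount $\simeq\alpha N^{-2}$.
At this moment the slacks of $r_{\nu+2}$ and $l_{\nu+2}$ are $\approx\kappa\delta/\alpha$ and $\approx\kappa^2\delta/\alpha$.
Hence $t_{\nu+2}$ occurs a time $\approx\kappa\delta/\alpha^2$ later, and
\[
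U_{\nu+2}\simeq\alpha N^{-2},\qquad\sigma_{\nu+2}\approx\kappa^2\delta/\alpha,\qquad R_{\nu+2}\approx\kappa^8\alpha^{-1}R.
\]
Thus $\log(R_{\nu+2}/R)=\nu^4+O(\nu^3)$, and (a) follows.
We also have $|\dot S_{l_{\nu+2}}|\leq\delta_{\nu+2}^{1/2}U_{\nu+2}$ and $S_{r_{\nu+1}}/\dot S_{r_{\nu+1}}\gtrapprox1$ at $t_{\nu+2}$, as the next stage requires.
The four joints that now retire have positive $S_i$ and $\dot S_i$ of size $R^{o(1)}$.

\medskip\noindent
{\bf Recovery of {\rm (P)}}. \
The quantities in the second part of (P) have all been shown to be at most $R^{o(1)}$.
During an amplification this uses only Lemma \ref{lem:Run} and the energy bound behind \eqref{Back}, so (P) is available on the whole interval of Lemma \ref{lem:Amp}.

We turn to the retired joints, in the original units.
The integral of $\max_i\tau_i$ over stage $\nu$ is $\lessapprox U_\nu$, and these bounds decrease rapidly with $\nu$.
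By \eqref{Open}, the total impulse of a joint $i$ after its retirement is thus at most $R_i^{-1/2}U_i$.
The same bound, with $R_{\nu_0}$ and $U_{\nu_0}$, holds at $\pm s_*$.
By \eqref{Red}, such impulses change the velocities $\dot S$ of retired joints by negligible fractions.

An active neighbor occurs only for $\omega_\pm$ during stage $\nu$.
It changes $\dot S_{\omega_-}\gtrapprox U_\nu/\alpha_\nu^{1/2}$ by at most $C\delta_\nu^{-1}\int\tau_{l_{\nu+1}}\lessapprox U_\nu$.
It changes $\dot S_{\omega_+}\gtrsim N_\nu U_\nu$ by at most $C2^\nu\int\tau_{r_\nu}\lesssim2^\nu m_\nu N_\nu^2U_\nu\lesssim U_\nu$.
This recovers (P) and proves the claims on $S_i$, $\dot S_i$, and $g_i$ in (d).

\medskip\noindent
{\bf The remaining bounds}. \
In the units of the stage, active joints have $g_i,h_i\leq R^{1+o(1)}$.
The maximum principle for \eqref{Red}, with \eqref{Wall}, gives $\tau_i\leq R^{1+o(1)}$, that is, $\tau_i\leq R^{2+o(1)}B_\nu$ in the original units.
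The weights $R_i^3B_i$ of neighboring joints differ by factors $R_i^{o(1)}$.
By \eqref{Open}, the ratio $\tau_i/(R_i^3B_i)$ therefore cannot have a maximum larger than $1$ at a retired joint.
This proves the upper bound in (b). It also gives $\tau_i\leq1$ at the initial walls, where $g_i\simeq R_{\nu_0}^{10}$.

Next, solve \eqref{Red} for $\tau_i$.
At a retired joint the term $h_i$ gives $\tau_i\geq R_i^{-20}B_i$.
At an active joint, $\tau_i$ is at least $R^{-1-o(1)}$ times the tension of either neighbor, and there are at most six active joints.
This proves the lower bound.

The claims on $Q_i$ and on the zeros follow from Lemmas \ref{lem:Run} and \ref{lem:Amp}, since $Q_i=R_i^{O(1)}$ in the units of its stage once the joint has opened.
Finally, each of the at least $N_n/2-3$ factors in \eqref{Seed} equals $R^{1+o(1)}$, which bounds the amplitude at birth.
\qed

\section{Solutions with surgery}\label{sec:Surg}
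In this section we assume that the data of Theorem \ref{Th} satisfy
\begin{equation}\label{Flat}
\bm{x}_0'=(1,0),\quad\bm{x}_1'=\bm{0}\quad\mbox{on}\quad[-2s_*,2s_*],\qquad\bm{x}_1'\not\equiv\bm{0}.
\end{equation}
We put $O=\mathbb{T}\setminus(-s_*,s_*)$, and use Lemma \ref{lem:Close} on the arc $\mathbb{T}\setminus(-2s_*,2s_*)$.
To a joint $i$ of cell $n$ we attach the objects $\Phi_i$ and $I_i$ of Section \ref{sec:Packet}, with $s_0=i$, $k=k_i$, $\vartheta=\vartheta_i$, and
\[
K=K_n=\exp(n^{5.1}),\qquad\Gamma=\Gamma_n=\exp(n^{5.2}).
\]
For the initial walls we take $n=\nu_0$.
Each of $R_i,K,\Gamma,k_i$ is larger than any fixed power of the preceding one.

Let $J_n$ and $\tilde J_n$ be the neighborhoods of radii $1/\Gamma_n$ and $2/\Gamma_n$ of the convex hull of the cells $n+2,n+3,\dots$.
They are disjoint from the $1/K$-neighborhoods of the joints present during $[t_n,t_{n+1})$.
Choose non-decreasing integers $2\leq d_n\leq n$ that tend to infinity so slowly that the constants below which depend on $d_n$ are at most $n$.
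Let $\|\cdot\|_n$ be the norm of $H^{d_n+1}\times H^{d_n}$, and put
\[
\mathcal{K}_n=\bigl\{Z_n\ \big|\ \operatorname{supp}Z_n\subset\overline{J_n},\ \|Z_n\|_n\leq\mathrm{e}^{-N_{n+1}}\bigr\},\qquad\mathcal{K}=\prod_{n\geq\nu_0}\mathcal{K}_n.
\]
The pair $Z_n$ of complex functions is a guess for the unborn cells at time $t_n$.

Given $Z\in\mathcal{K}$, we define a {\it solution with surgery} as follows.
At $t=0$ we take $(\bm{u},\dot{\bm{u}})=(\bm{x}_0',\bm{x}_1')$ on $O$. On $[-s_*,s_*]$ we use \eqref{Graph} with
\[
(z,\dot z)=\sum_i(q_i,\dot q_i)\Phi_i+Z_{\nu_0},
\]
where $(q_i,\dot q_i)$ are the initial values of Section \ref{sec:Red}.
We apply Lemma \ref{lem:Close} and solve \eqref{Eq}.
We put $\tau_i=\tau(i,t)$, define $q_i$ by $\ddot q_i=-k_i^2\tau_iq_i$, and define the times $t_n$ from these functions as before.
At each $t_n$, $n>\nu_0$, we discard $(z,\dot z)$ on $\tilde J_{n-1}$ and replace it by
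\begin{equation}\label{New}
Z_n^+=Z_n+\sum_{i\in\mathrm{cell}\ n+1}(q_i(t_n)\Phi_i,0),
\end{equation}
with the amplitudes given by \eqref{Seed}. We then apply Lemma \ref{lem:Close} again and continue.

\begin{proposition}\label{prop:Surg}
If $\nu_0$ is large, then for every $Z\in\mathcal{K}$ this construction can be carried out for all $n$, and the $q_i$ solve the reduced system.
There are constants $C_0,C_1$, depending only on the data, such that the following hold on $[t_n,t_{n+1})$.
\begin{itemize}
\item[{\rm (A1)}] For $|s|\leq\frac32s_*$, \eqref{Graph} holds and $z$ is supported in the interiors of the $I_i$ and of $\tilde J_n$.
\item[{\rm (A2)}] Every present joint satisfies \eqref{Hyp} from its birth on, and hence \eqref{Approx}.
\item[{\rm (A3)}] The part of $(z,\dot z)$ in $\tilde J_n$ has norm $\|\cdot\|_n$ at most $\mathrm{e}^{-N_{n+1}/3}$.
\item[{\rm (A4)}] $C_0^{-1}\leq\tau\leq C_0$ on $O$, $\|(\bm{u}',\dot{\bm{u}})\|_{H^1(O)}\leq C_1$, and $\Var_O\leq1$ from $t=0$ on.
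\end{itemize}
Moreover, let $\ddot w=(\tau w)''$ on $[t_n,t_{n+1}]$, with $(w,\dot w)$ supported in $\overline{J_n}$ at one time.
Then its support spreads by less than $1/(4\Gamma_n)$, and
\begin{equation}\label{Prop}
\|(w,\dot w)(t)\|_n\leq\mathrm{e}^{N_{n+1}/2}\|(w,\dot w)(t')\|_n\quad\mbox{for all}\quad t,t'\in[t_n,t_{n+1}].
\end{equation}
\end{proposition}

\begin{proof}
We assume (A1)--(A4) up to some time and improve them.
This suffices, because they bound the $H^3\times H^2$ norm on each $[t_n,t_{n+1}]$, and $\|\dot{\bm{u}}\|_{L^2(O)}$ will stay bounded from below.

\medskip
{\bf The reduced system}.
By Proposition \ref{prop:Packet},
\[
\int_{I_i}|\dot{\bm{u}}|^2=h_i+O(K^C\Gamma^{-1/2}B_i),\qquad\int_{I_i}\tau|\bm{u}'|^2=g_i\tau_i+O(K^C\Gamma^{-1/2}B_i),
\]
and both integrals are at most $K^CB_i$.
We test the equation for $\tau$ with the piecewise linear function that equals $1$ at $i$ and vanishes at its two neighbors and beyond.
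This function is $1+O(KL)$ on $I_i$ and $O(KL)$ on the neighboring packets.
The contribution of $\tilde J_n$ is negligible by (A3). We obtain \eqref{Red} with \eqref{Err}.

At $t=0$ the same computation needs no assumption, since the packets are explicit and $\|\tau\|_{W^{1,\infty}}\lesssim\|\dot{\bm{u}}\|_{L^2}^2\leq R_{\nu_0}^{1+o(1)}$ by \eqref{Green}.
This bound also gives $\tau\leq1$ at the initial walls, and hence the bounds on $O$ derived below. So the argument can be started.

Proposition \ref{prop:Red} now improves all of \eqref{Hyp} except the bound for $\Var_I$.
It shows that $T=\lim t_n\leq R_{\nu_0}/\lambda_{\nu_0}$ is small.
Between the packets $\tau$ is affine, up to a negligible error on $\tilde J_n$.
Thus, with $R$ and $B$ of the current stage,
\begin{equation}\label{TauJ}
R^{-C}B\leq\tau\leq R^CB\quad\mbox{on}\quad\tilde J_n,\qquad\|\tau\|_{H^{d_n+2}(\tilde J_n)}\leq R^CB.
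\end{equation}
Also $\lambda_n^{-C}\leq\tau\leq\lambda_n^C$ on $\mathbb{T}$.

Supports move with speed at most $\sqrt\tau$.
The distance traveled is $\lesssim K^{3/2}/k_i\ll L$ for a packet, at most $R^C/\lambda_n\ll1/\Gamma_n$ in $\tilde J_n$, and at most $\sqrt{C_0}\,T$ in $O$.
This improves (A1) and proves the claim on the support of $w$.

\medskip
{\bf Variation of the tension}.
By (A3), Proposition \ref{prop:Red}(c), and Lemma \ref{lem:Close}, the surgery at $t_n$ changes $(\bm{u}',\dot{\bm{u}})$ by $O(\mathrm{e}^{-N_n/3})$ in $H^1$.
By \eqref{Green}, $\log\tau$ then jumps by at most $\mathrm{e}^{-N_n/4}$.
In particular, \eqref{TauJ} shows that newborn joints satisfy \eqref{Hyp} at birth.

Between surgeries we split \eqref{Dtau} according to the location of $\xi$.
By Lemma \ref{lem:G}(i), a set $E$ contributes at most $\int_EG(\xi,\xi)|H|\tau^{-1}\dd\xi$ to $\|\dot\tau/\tau\|_{L^\infty}$.
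Integrated over all times, the contributions of $O$ and of the sets $\tilde J_n$ tend to zero as $\nu_0\to\infty$.
For a joint, Proposition \ref{prop:Packet} and Lemma \ref{lem:G}(ii) give
\[
\|H\|_{L^1(I_i)}\lesssim\tau_i\bigl(|\dot g_i|+K^C\Gamma^{-1/2}/\vartheta_i\bigr),\qquad G(\xi,\xi)\lesssim\frac1{1+g_i}\quad\mbox{on}\quad I_i.
\]
So its contribution to $\Var_{\mathbb{T}}$ is at most $\Gamma^{-1/3}$ plus a constant times the variation of $\log(1+g_i)$.
Since $\tau_i>0$, the zeros and extrema of $q_i$ alternate.
This variation is therefore $\lesssim(1+\mbox{number of zeros})\log R_i$. By Proposition \ref{prop:Red}(c),
\begin{equation}\label{VarN}
\Var_{\mathbb{T}}\lesssim n^6N_n\quad\mbox{on}\quad[t_n,t_{n+1}].
\end{equation}

These bounds are not summable, but old joints are shielded from late cells.
For a joint $i'$ of cell $n'$ we have $\int\|H\|_{L^1(I_{i'})}\dd t\leq R_{i'}^5B_{i'}$.
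From its birth on, it lies between the retired joints $r_{\nu+1}$ and $l_\nu$ for every $\nu\leq n'-3$.
By Lemma \ref{lem:G}(iii) and Proposition \ref{prop:Red}(d), each such pair gains a factor $R_\nu^{-1/2}$ in $G(s,\xi)$, provided that $s$ is not between the preceding pair.
The initial walls gain a factor $CR_{\nu_0}^{-10}$ when $s\in O$.

Let $i$ belong to cell $n$, with $n=\nu_0$ for an initial wall.
The cells $n'\leq2n$ contribute $\lesssim n^6N_{2n}\ll K_n$ to $\Var_{I_i}$.
For $n'>2n$ the gain is $\exp(-cn'^6)$, while $R_{i'}^5B_{i'}/\tau_i\leq\exp(Cn'^{11/2})$.
Hence $\Var_{I_i}\leq K_n/2$, and (A2) is improved.

For $s\in O$, we recall that $B_{\nu_0}=1$ and that $R_\nu^5B_\nu$ grows only by a factor $R_\nu^{o(1)}$ per stage.
So all cells together contribute at most $R_{\nu_0}^{-4}$ to $\Var_O$.
The variation of $\log(1+g_i)$ at the initial walls is small as well. Hence $\Var_O\leq\frac12$.

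\medskip
{\bf The outer arc and the unborn cells}.
As $T$ is small, $\|\dot{\bm{u}}\|_{L^2(O)}$ and $\|\bm{u}'\|_{L^2(O)}$ stay close to their positive initial values, and $\bm{u}$ stays uniformly close to $\bm{x}_0'$ on $O$.
Outside the initial walls we have $-\tau''\leq|\dot{\bm{u}}|^2$, with boundary values at most $2$. This bounds $\tau$ from above.
Comparison with the Dirichlet problem on $\mathbb{T}\setminus(-s_*/2,s_*/2)$ bounds $\tau$ from below on $O$.
Both bounds depend only on the data, which fixes $C_0$.
Then \eqref{Energy} and $\Var_O\leq1$ improve the bound by $C_1$, if $C_1$ is large in terms of $C_0$ and the data.

Finally, we apply \eqref{Energy} on $\tilde J_n$.
By \eqref{TauJ}, its last term is at most $R^C\sqrt B\,E_{d_n}$, and $\int R^C\sqrt B\dd t\leq R^{C+1}/\lambda_n\leq1$.
By \eqref{VarN}, the norm $\|\cdot\|_n$ thus changes by a factor of at most $\lambda_n^C\exp(Cn^6N_n)$.
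Since $N_{n+1}\geq\mathrm{e}^{2n}N_n$, this proves \eqref{Prop}, which in turn improves (A3).
\end{proof}

\section{Blow-up solutions}\label{sec:Proof}
\begin{proposition}\label{prop:Fix}
There is $Z\in\mathcal{K}$ for which no surgery at a time $t_n>0$ changes the solution.
The resulting solution of \eqref{Eq} is smooth on $\mathbb{T}\times[0,T)$, where $T=\lim t_n$.
\end{proposition}

\begin{proof}
Given $Z\in\mathcal{K}$, let $\tau$ be the tension of the solution with surgery.
Solve $\ddot w=(\tau w)''$ backward on $[t_n,t_{n+1}]$ from $(w,\dot w)(t_{n+1})=Z_{n+1}^+$, and put $\Psi(Z)_n=(w,\dot w)(t_n)$.
By \eqref{New} and Proposition \ref{prop:Red}(c),
\[
\|Z_{n+1}^+\|_n\leq\mathrm{e}^{-N_{n+2}}+\lambda_n^{Cn}\exp(-cn^5N_{n+1})\leq\mathrm{e}^{-2N_{n+1}}.
\]
The support of $Z_{n+1}^+$ lies in $J_n$, at distance at least $1/(2\Gamma_n)$ from its boundary.
So Proposition \ref{prop:Surg} gives $\Psi(\mathcal{K})\subset\mathcal{K}$.

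With the product of the $L^2$ topologies, $\mathcal{K}$ is a compact convex subset of a Fr\'echet space.
To see that $\Psi$ is continuous, take a convergent sequence in $\mathcal{K}$ and argue by induction on $n$.
On $[t_n,t_{n+1}]$, and slightly beyond, the corresponding solutions are uniformly bounded in $H^4\times H^3$.
By compactness and uniqueness they converge in $H^3\times H^2$.
Hence the tensions, the amplitudes $q_i$, and the solutions $w$ converge.
The times $t_{n+1}$ converge, because collisions are simple zeros and the two slacks cross transversally.
The surgery itself is continuous. The Schauder--Tychonoff theorem now provides a fixed point $Z$.

For this $Z$, the part of $z$ in $\tilde J_n$ and the function $w$ solve the same linear equation with the same data at $t_n$.
Therefore the discarded field at $t_{n+1}$ equals its replacement $Z_{n+1}^+$, and Lemma \ref{lem:Close} changes nothing either.

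At time $t_n$ the solution is smooth outside $\tilde J_n$, by the persistence noted after \eqref{Energy}.
Hence $(\bm{x},\dot{\bm{x}})(t_n)\in H^{d_n+2}\times H^{d_n+1}$.
The local existence theorem, applied backward in time, gives the same regularity on $[0,t_n]$.
As $d_n\to\infty$, the solution is smooth in $s$, and by the equations also in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th}]
We first reduce to \eqref{Flat}.
If $\bm{x}_1'\equiv\bm{0}$, we add to it a small nonzero smooth field of mean zero orthogonal to $\bm{x}_0'$.
Next, let $\psi$ be a smooth map of $\mathbb{T}$ that equals $0$ for $|s|\leq2s_*$ and the identity for $|s|\geq4s_*$, with $|\psi'|\leq3$.
Let $\eta$ be a cut-off function that equals $0$ and $1$ on these two sets, respectively.
As $s_*\to0$, the pair $(\bm{x}_0'\circ\psi,\eta\,\bm{x}_1'\circ\psi)$ tends to $(\bm{x}_0',\bm{x}_1')$ in $H^1\times L^2$.
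We close it up by Lemma \ref{lem:Close} on a fixed arc away from $0$.
Thus we may assume \eqref{Flat}.

Take the solution of Proposition \ref{prop:Fix}, with the same initial means of $\bm{x}$ and $\dot{\bm{x}}$ as $(\bm{x}_0,\bm{x}_1)$.
By \eqref{Approx}, Proposition \ref{prop:Red}(b), and interpolation, the packets contribute $\lesssim\sum_iR_i^6k_i^{m-2}$ to $\|\bm{u}(t)-\bm{x}_0'\|_{H^{m-1}}$.
This tends to zero as $\nu_0\to\infty$, and so do the contributions of $O$ and $\tilde J_n$.
The function $\dot{\bm{u}}(0)-\bm{x}_1'$ is at most $\lambda_{\nu_0}^{o(1)}$ in $L^2$ and at most $\lambda_{\nu_0}^{-1/2+o(1)}$ in $L^1$.
By interpolation, $\dot{\bm{x}}(0)-\bm{x}_1$ is small in $H^{m-1}$.
We fix $\nu_0$ so large that \eqref{Close} holds and $T<\epsilon$.

Now let $t\in[t_\nu,t_{\nu+2})$ with $\nu\to\infty$, and write $\lambda=\lambda_\nu$.
By Proposition \ref{prop:Red}(a), the quantities $R_\nu$, $U_\nu$, $\Gamma_\nu$, and $\lambda_{\nu\pm2}/\lambda$ are $\lambda^{o(1)}$. Hence
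\[
\vartheta_\nu=\frac{R_\nu}{\lambda^2U_\nu}=\lambda^{-2+o(1)},\qquad T-t=\lambda^{-2+o(1)},\qquad B_\nu=\lambda^{2+o(1)}.
\]
There are $O(\nu)$ joints. Summing \eqref{Approx} over them and using Proposition \ref{prop:Red}(b), we get
\[
\|\bm{u}'\|_{L^2}\leq\lambda^{o(1)},\qquad\|\bm{u}''\|_{L^2}+\|\dot{\bm{u}}\|_{L^2}\leq\lambda^{1+o(1)},\qquad\|\dot{\bm{u}}'\|_{L^2}+\|\tau\|_{L^\infty}\leq\lambda^{2+o(1)}.
\]
The Gagliardo--Nirenberg inequality and the conservation of $\|\dot{\bm{x}}\|_{L^2}$ yield all the upper bounds in \eqref{Rate1} and \eqref{Rate2}.

For the lower bounds we use the retired joint $i=l_{\nu-2}$, for which $|I_i|=\lambda^{-1+o(1)}$.
By Proposition \ref{prop:Red}(b) and (d),
\[
\tau_i=\lambda^{2+o(1)},\qquad|q_i|=\lambda^{-1+o(1)},\qquad|\dot q_i|=\lambda^{1+o(1)}.
\]
Both $|q_i|$ and $\vartheta_i|\dot q_i|$ equal $R_i^{o(1)}Q_i$, so the errors in \eqref{Approx} are negligible.
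Thus $\|\bm{u}'\|_{L^2(I_i)}=\lambda^{o(1)}$, while $\|\bm{u}''\|_{L^2(I_i)}$ and $\|\dot{\bm{u}}\|_{L^2(I_i)}$ are $\lambda^{1+o(1)}$.
With H\"older's inequality on $I_i$, this gives the lower bounds in \eqref{Rate2}.
Finally, $\dot z$ is the transverse component of $\dot{\bm{x}}'$, so an integration by parts gives
\[
|\dot q_i|\lesssim\Bigl|\int\dot z\,\overline{\Phi_i}\dd s\Bigr|\lesssim k_i\|\dot{\bm{x}}\|_{L^2(I_i)}\leq k_i|I_i|^{\frac12-\frac1p}\|\dot{\bm{x}}\|_{L^p}.
\]
Therefore $\|\dot{\bm{x}}\|_{L^p}\geq\lambda^{\frac12-\frac1p+o(1)}=(T-t)^{-\frac14+\frac1{2p}+o(1)}$, and the theorem is proved.
\end{proof}

\end{document}
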